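# Deterministic Hitting Sets for All Long Shortest Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a graph with $n$ vertices and $m$ edges, a random set of $O((n/h)\log n)$ vertices hits a shortest path between every two vertices whose shortest paths have at least $h$ vertices. Many algorithms draw such a sample and then spend $\widetilde O(mn/h)$ time searching from it. Alon, Chechik and Cohen [ICALP 2019] removed the sample from two of these algorithms and asked for further derandomizations.

We derandomize the sampling step itself. For every directed graph with weights in $[1,W]$ and every $h$, we deterministically compute such a set, of the same size, in $O((mn/h)\,\mathrm{polylog}(nW))$ time. The earlier general constructions take $\widetilde O(mn)$ time. Our main tool is a structural theorem: every weighted directed graph has a linear layout of $O(n)$ vertex copies in which every shortest path crosses every cut only polylogarithmically many times.

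We also show that some cost is unavoidable. Under the Nondeterministic Strong Exponential Time Hypothesis, no deterministic construction runs in $O(m^{9/8-\epsilon})$ time. A deterministic construction running in $O(m^{2-\epsilon})$ time for all $h$ would imply that $\mathsf{E}^{\mathsf{NP}}$ does not have polynomial-size formulas.

## 1 Introduction

Algorithms for shortest paths often treat paths with few edges and paths with many edges separately. The first kind is handled by a method tailored to the problem. The second kind is usually handled by choosing a small set of pivots that meets the long paths and running a search from each pivot. This pattern appears in algorithms for replacement paths, hopsets and dynamic distances. The choice of pivots is often their only random step.

**The Hub Set problem** (see, *e.g.*, [UY91, Kin99, Zwi02, KŁ19, KS21]). Let $G=(V,E)$ be a directed graph with $n$ vertices, $m$ edges and real weights in $[1,W]$. Fix one *canonical* shortest path for every reachable pair, by the tie-breaking rule of Section 2. If shortest paths are unique, then they are all canonical. An *$h$-hub set* is a set of vertices that meets every canonical path with $h$ vertices. The problem is to find a small $h$-hub set, given $G$ and $1\le h\le n$.

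There are at most $n^2$ canonical paths, so a randomized solution does not even have to read the graph.

**Lemma 1 (sampling lemma [UY91]).** *For a large enough constant $c$, a random set of $c(n/h)\log n$ vertices is an $h$-hub set with high probability.*

A deterministic algorithm can hit an explicit list of paths greedily. The difficulty is to obtain the list, since computing all canonical paths is usually slower than the algorithm being derandomized. Alon, Chechik and Cohen [ACC19] overcame this for the replacement paths algorithm of Roditty and Zwick [RZ12] and for the distance sensitivity oracle of Weimann and Yuster [WY13]. In each case they used the structure of the problem to find a short list of critical paths. They closed by asking for derandomizations of more algorithms.

In this paper we show that, for the shortest paths of a given graph, no problem-specific structure is needed. Throughout, $\widetilde O$ hides factors polylogarithmic in $nW$.

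### 1.1 Derandomizing the Sampling Lemma of Ullman and Yannakakis [UY91]

**Theorem 2.** *There is a deterministic algorithm that, given $G$ and $h$, computes an $h$-hub set of size $O((n/h)\log n)$ in $\widetilde O(mn/h)$ time.*

The size equals that of Lemma 1. Up to polylogarithmic factors, the time is that of one Dijkstra search from each hub. So consider any algorithm that samples pivots to hit long shortest paths of an explicitly given graph and then searches from all of them. Theorem 2 removes this randomness at polylogarithmic cost.

To our knowledge, the best earlier deterministic bound for general graphs was $\widetilde O(mn)$ [KS21]. For $h=\sqrt n$ we obtain $\widetilde O(m\sqrt n)$, and for $h=n/\mathrm{polylog}\,n$ we obtain near-linear time.

The $\widetilde O(m\sqrt n)$ replacement paths theorem of [ACC19] follows from one application of Theorem 2 (Section 3.3). Here are three more consequences.

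**Corollary 3.** *Each of the following can be computed deterministically.*

1. *An exact hopset with $O((n/h)^2\log^2 n)$ edges and hopbound $2h$, in $\widetilde O(mn/h)$ time. That is, a set of additional edges that changes no distance and lets every finite distance be attained with at most $2h$ edges.*
2. *For $0<\epsilon<1$, a number in $[(1-\epsilon)\Gamma,\Gamma]$, in $\widetilde O(mn/(\epsilon\Gamma))$ time. Here $\Gamma$ is the largest number of vertices on a canonical path.*
3. *For an undirected graph with unique shortest paths and any $f\ge1$, a set of $O((fn/h)\log n)$ vertices that meets every $h$-vertex shortest path of $G\setminus F$, for every set $F$ of at most $f$ edges. The time is $\widetilde O(fmn/h)$.*

### 1.2 Limits on Faster Derandomization

Since the random sample is free, one may hope for a deterministic construction in near-linear time for every $h$. We give two reasons not to expect one. Both hold for polynomially bounded integer weights.

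The Nondeterministic Strong Exponential Time Hypothesis (NSETH) [CGI+16] concerns refutations of CNF formulas. It states that for every $\delta>0$ there is a clause width for which unsatisfiability on $\nu$ variables cannot be verified in nondeterministic time $O(2^{(1-\delta)\nu})$.

**Theorem 4.** *Assume NSETH and let $\epsilon>0$. No deterministic algorithm computes, for all $G$ and $h$, an $h$-hub set of size $n^{1+o(1)}/h$ in $O(m^{9/8-\epsilon})$ time.*

**Theorem 5.** *Let $\epsilon,\gamma>0$. Suppose a deterministic algorithm computes, for all $G$ and all $h\le n^\gamma$, an $h$-hub set of size $n^{1+o(1)}/h$ in $O(m^{2-\epsilon})$ time. Then $\mathsf{E}^{\mathsf{NP}}$ does not have polynomial-size formulas.*

Theorem 4 is a conditional polynomial separation between randomized and deterministic time for this problem. Theorem 5 concerns small $h$. On sparse graphs with $h=n^\gamma$, Theorem 2 has exponent $2-\gamma$. Replacing it by one constant below $2$ for all $\gamma$ would prove a long-sought circuit lower bound.

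### 1.3 Technical Contribution and Our Derandomization Framework

In an acyclic graph, a path moves in one direction through a topological order. A path with $h$ vertices therefore advances by at most about $n/h$ positions per step on average, and many of its short subpaths lie in small intervals of the order. Our main technical contribution is an analogue of a topological order for the shortest paths of an arbitrary directed graph.

A *layout* is a sequence $x_1,\dots,x_N$ of vertices, with repetitions allowed. A *placement* of a path $(v_0,\dots,v_k)$ is a sequence of positions $p_0,\dots,p_k$ with $x_{p_i}=v_i$. The edge $(v_i,v_{i+1})$ *crosses the cut* $c$ if $\min(p_i,p_{i+1})\le c<\max(p_i,p_{i+1})$.

**Theorem 6.** *One can deterministically compute, in $\widetilde O(m)$ time, a layout with $N=O(n)$ positions and total degree $O(m)$ with the following property. Every shortest path has a placement in which each cut is crossed by at most $\kappa=O(\log^2 n\,\log^2(nW))$ of its edges.*

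The algorithm of Theorem 2 then has three steps.

> **Step 1.** Compute the layout. Every long canonical path has a long suffix whose prefixes of all lengths stay in proportionally small windows of the layout.
>
> **Step 2.** Process windows of doubling size. In each window, search only from the $\widetilde O(n/h)$ hubs inherited from the previous level, and only inside the window. This yields a short list of critical paths.
>
> **Step 3.** Hit the list greedily to obtain the hubs of the window.

The windows of one level contain $O(m)$ edges in total, so each level costs $\widetilde O(mn/h)$ time. The sets at intermediate levels need not be hub sets of their windows. It is enough that they follow the suffix from Step 1.

### 1.4 Related Work – Hub Doubling and Path Covers

Computing hubs for longer paths from hubs for shorter paths goes back to the bridging sets of Zwick [Zwi02] and the blocker sets of King [Kin99]. It was developed further by Karczmarz and Łącki [KŁ19], and by Karczmarz and Sankowski [KS21], who obtain $\widetilde O(mn)$ time under a slightly different definition of hubs. In these constructions the first levels search from almost all vertices. We keep the doubling idea and use the layout to make those searches local.

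The decomposition in Section 4.1 is a version of the *path covers* of Haeupler, Jiang and Saranurak [HJS25]; see also the independent work of Li [Li25]. The padded ball growing used there is theirs, and we include a proof of the form we need. Recursive directed decompositions were also used to approximate distances by acyclic graphs [AHW25, Fil25]. What we add is the bound on cut crossings for every exact shortest path, and its use for finding hubs.

### 1.5 More Related Work

**Derandomized graph algorithms.** Harada and Terao [HT26] solve unweighted replacement paths deterministically in $O(m\sqrt n)$ time, using BFS layers as pivots. Karczmarz and Sankowski [KS23] derandomize a dynamic distance oracle by hitting paths that their data structure already stores. Bals *et al.* [BDH+26] construct shortcut sets, which preserve reachability, deterministically in $\widetilde O(mn/\beta)$ time for diameter $\beta=O(n^{1/3})$. Karthik and Parter [KP21] derandomize replacement path coverings, answering another question of [ACC19].

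**Hardness of derandomization.** Theorem 4 uses the arithmetization in Williams's Merlin–Arthur protocol for counting satisfying assignments [Wil16]. Chen and Tell [CT21] used that protocol to bound the overhead of general derandomization from below. Abboud and Backurs [AB17] derived circuit lower bounds from fast deterministic algorithms for a problem in $\mathsf P$, as Theorem 5 does. Our graphs force straight paths by convexity and change one coordinate at a time, following [Hes03, CE06].

### 1.6 Outline

Section 2 fixes notation. Section 3 derives Theorem 2 and Corollary 3 from the layout, and Section 4 constructs the layout. Section 5 proves Theorems 4 and 5. Section 6 lists open questions.

## 2 Preliminaries

Graphs have no parallel edges, and we take $m=\max\{|E|,n\}$. We write $d_G(u,v)$ for distance, $G[U]$ for an induced subgraph, and $[a]=\{1,\dots,a\}$. Nonnegative integer weights are also covered, by replacing each weight $w$ with $nw+1$.

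The *mass* of a vertex is $\mu(v)=\deg(v)+\lceil m/n\rceil$, where $\deg$ counts incoming and outgoing edges. The mass of a set is the sum of the masses of its vertices. Thus $\mu(V)\le4m$, and a search in $G[U]$ takes $O(\mu(U)\log n)$ time.

Number the vertices. Compare two paths with the same endpoints first by length, then by number of edges, and then lexicographically by their reversed vertex sequences. The smallest path is *canonical*.

**Lemma 7.** *Subpaths of canonical paths are canonical. A canonical path of $G$ that lies in $U$ is canonical in $G[U]$. The canonical paths from a source form a tree, which Dijkstra's algorithm computes.*

*Proof.* Replacing a subpath by a smaller one with the same endpoints gives a smaller walk. If this walk is not simple, removing a cycle shortens it. This proves the first claim. The second holds because $G[U]$ only has fewer competing paths. For the third, run Dijkstra's algorithm with keys (length, number of edges), and give each vertex its lowest-numbered predecessor that attains its key. ∎

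We use the greedy hitting set algorithm in the following form.

**Lemma 8 (see [ACC19, Section 1.3]).** *Given at most $n^2$ subsets of $U\subseteq V$, each of size $\ell$, one can deterministically find a set of $O((|U|/\ell)\log n)$ vertices that meets all of them. The time is $O(\log n)$ times the total size of the subsets.*

## 3 Deterministic Hub Sets in $\widetilde O(mn/h)$ Time

For $h<8$ we output $V$, so assume $h\ge8$. Compute the layout of Theorem 6. Section 4 shows that it contains every vertex and that $\sum_p\mu(x_p)\le 11m$. Put
$$s=\lceil 4\kappa N/h\rceil,\qquad J=\lfloor\log_2(h/4)\rfloor .$$
Then $s=\widetilde O(n/h)$ and $J\ge1$.

### 3.1 Step 1: the Method of Slow Suffixes – Confining a Path to Small Windows

Call a path with placement $p_0,p_1,\dots$ *slow* if $|p_t-p_0|\le st$ for every $t$.

**Lemma 9.** *Every shortest path with $h$ vertices has a suffix with at least $3h/4$ vertices that has a slow placement.*

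*Proof.* Take the placement from Theorem 6, and let $\tau(i)=\sum_{t<i}|p_{t+1}-p_t|$. An edge crosses exactly $|p_{t+1}-p_t|$ cuts, so $\tau(i)\le\kappa N$.

Choose $i$ maximizing $\tau(i)-si$. The value at $0$ is zero, so $si\le\tau(i)\le\kappa N$, and hence $i\le h/4$. By maximality,
$$|p_{i+t}-p_i|\le\tau(i+t)-\tau(i)\le st$$
for every $t$. So the suffix starting at $v_i$ is slow. ∎

### 3.2 Steps 2 and 3: the Method of Doubling Windows – Computing the Hubs

The following procedure turns a set of sources into a set of hubs. It keeps its list short by considering only paths that extend to twice their length, a device also used in [ACC19].

**Lemma 10.** *Given $U,S\subseteq V$ and $\ell\ge1$, a deterministic procedure $\mathrm{Thin}(U,S,\ell)$ returns a set of $O((|U|/\ell)\log n)$ vertices in $O((|S|+1)\mu(U)\log n)$ time. If a canonical path of $G$ has $2\ell$ vertices, starts in $S$ and lies in $U$, then one of its first $\ell$ vertices is returned.*

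*Proof.* For each $z\in S\cap U$, compute the tree of canonical paths from $z$ in $G[U]$. For each vertex at depth $\ell-1$ that has a descendant at depth $2\ell-1$, list its path from the root.

The subtrees of these vertices are disjoint, and each has more than $\ell$ vertices. So one tree contributes at most $|U|/\ell$ paths, of total size at most $|U|$. Apply Lemma 8 to the list. By Lemma 7, the first $\ell$ vertices of any path as in the statement form a listed path. ∎

For $0\le j\le J$, split the positions into consecutive *level-$j$ blocks* of $b_j=s2^{j+1}$ positions each. The last block may be shorter. A level-$(j+1)$ block is the union of at most two level-$j$ blocks, its *children*. The *window* $U(B)$ of a block $B$ is the set of vertices placed in $B$ or in an adjacent block of the same level.

Since $b_J>sh/4\ge N$, level $J$ has a single block $B^*$.

> **Algorithm Hubs$(G,h)$**
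> 1. For each level-$0$ block $B$, let $H(B)$ be the set of vertices placed in $B$.
> 2. For $j=0,\dots,J-1$ and each level-$(j+1)$ block $B$, let $S$ be the union of $H(B')$ over the children $B'$ of $B$, and set $H(B)=\mathrm{Thin}(U(B),S,2^j)$.
> 3. Return $H(B^*)$.

**Lemma 11.** *Let $B$ be a level-$j$ block. Suppose a canonical path with at least $2^{j+1}$ vertices has a slow placement with $p_0\in B$. Then one of its first $2^j$ vertices belongs to $H(B)$.*

*Proof.* We use induction on $j$. For $j=0$, the first vertex belongs to $H(B)$.

Let $B$ be at level $j+1$, and let $(v_0,v_1,\dots)$ be such a path with at least $2^{j+2}$ vertices. Apply the induction hypothesis to the child $B'$ containing $p_0$. It gives $t<2^j$ with $v_t\in H(B')$.

The subpath $(v_t,\dots,v_{t+2^{j+1}-1})$ is canonical, and its indices are below $2^{j+2}$. By slowness, its positions are within $s2^{j+2}=b_{j+1}$ of $p_0$, so it lies in $U(B)$. By Lemma 10, $H(B)$ contains a vertex $v_r$ with $r\le t+2^j-1<2^{j+1}$. ∎

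**Proof of Theorem 2.** Consider a canonical path with $h$ vertices. Its slow suffix from Lemma 9 is canonical and has at least $3h/4\ge2^{J+1}$ vertices. By Lemma 11 it meets $H(B^*)$.

The last call to Thin has $|U|\le n$ and $\ell=2^{J-1}>h/16$. So the output has $O((n/h)\log n)$ vertices.

For the running time, a level-$0$ set has at most $2s$ vertices. A level-$(j+1)$ window has at most $3b_{j+1}=12s2^j$ vertices, so its set has $O(s\log n)$ vertices. Every call to Thin therefore has $O(s\log n)$ sources.

Each position contributes to at most three windows of a level, so these windows have total mass at most $33m$. One level costs $O(sm\log^2n)$ time, and all levels together cost $O(sm\log^3 n)=\widetilde O(mn/h)$. ∎

### 3.3 Applications

**Proof of Corollary 3.**

1. Compute an $h$-hub set and search from each hub. Join each ordered pair of hubs at finite distance by an edge of that length. A canonical path with at least $h$ vertices has a hub among its first $h$ vertices and a hub among its last $h$ vertices. Shortcutting from its first hub to its last hub leaves fewer than $2h$ edges.

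2. For $g=n,n/2,n/4,\dots$, compute an $\lceil\epsilon g\rceil$-hub set. Let $\Gamma'$ be the largest number of vertices on a canonical path starting at a hub. Stop and output $\Gamma'$ once $\Gamma'\ge g$.

   Always $\Gamma'\le\Gamma$. If $g\le\Gamma$, a longest canonical path has a hub among its first $\lceil\epsilon g\rceil$ vertices, so $\Gamma'\ge\Gamma-\epsilon g$. The output is therefore at least $(1-\epsilon)\Gamma$. The process stops at the latest when $g$ first drops to $\Gamma/2$ or below, which gives the time bound.

3. We use the restoration lemma of Afek *et al.* [ABK+02]. In a weighted undirected graph, every shortest path of $G\setminus F$ consists of at most $|F|+1$ shortest paths of $G$, interleaved with at most $|F|$ edges. One of these paths has at least $h/(f+1)$ vertices, so an $\lceil h/(f+1)\rceil$-hub set suffices. ∎

**Replacement paths.** Let $G$ be unweighted, let $P$ be a shortest path, and let $G'=G\setminus E(P)$. The algorithm of [RZ12] handles detours with at most $\lceil\sqrt n\rceil$ edges deterministically. For a longer detour, from $u$ to $v$, it needs a pivot $r$ with $d_{G'}(u,r)+d_{G'}(r,v)=d_{G'}(u,v)$. An $\lceil\sqrt n\rceil$-hub set of $G'$ contains such a pivot. This recovers the deterministic $\widetilde O(m\sqrt n)$ bound of [ACC19].

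## 4 Constructing the Layout

Fix the parameters
$$L=\lceil\log_2(nW)\rceil,\quad D=\lceil\log_{4/3}(4m)\rceil+1,\quad \eta=\frac1{2D(L+1)},\quad \lambda=2\left\lceil\frac{2\ln(4m)}{\eta}\right\rceil+2 .$$
Note that $\lambda=O(\log^2n\,\log(nW))$.

### 4.1 One Distance Scale

**Lemma 12 (cf. [HJS25]).** *Given a nonempty $U\subseteq V$ and $\rho>0$, a deterministic procedure $\mathrm{Split}(U,\rho)$ returns a sequence $C_1,\dots,C_q$ of nonempty subsets of $U$ in $O(\mu(U)\log^2n)$ time, such that:*

- *(a) $\sum_i\mu(C_i)\le(1+2\eta)^D\mu(U)$.*
- *(b) $d_G(u,v)\le\lambda\rho$ whenever $u$ and $v$ lie in the same set $C_i$.*
- *(c) The vertex sequence of every path in $G[U]$ of length at most $\rho$ can be cut into consecutive pieces lying in $C_{i_1},\dots,C_{i_r}$, with $i_1<\dots<i_r$.*

*Proof.* Let $M=\mu(U)$. Start with $A=U$ and two empty lists, *left* and *right*.

**Balls.** For $z\in A$, let $B_i$ be the set of vertices at distance at most $i\rho$ from $z$ in $G[A]$. Take the least $i\ge0$ with $\mu(B_{i+1})\le(1+\eta)\mu(B_i)$. Call $B^+=B_i$ the *out-ball* and $\hat B^+=B_{i+1}$ its *padding*. Since $(1+\eta)^i\le4m$, we have $i+1\le\lambda/2$.

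Define the *in-ball* $B^-$ and its padding $\hat B^-$ in the same way, using distances to $z$. A ball is *light* if its mass is at most $M/2$.

**The procedure.** While $A\neq\emptyset$, pick any $z\in A$.

If one of the two balls is light, *peel* a light ball as follows. For an out-ball, put $\hat B^+$ at the front of the right list and delete $B^+$ from $A$. For an in-ball, put $\hat B^-$ at the end of the left list and delete $B^-$ from $A$.

If neither ball is light, end the loop and form the three sets
$$A_1=A\setminus B^+,\qquad C=\hat B^+\cap\hat B^-,\qquad A_2=\hat B^+\setminus B^- .$$

After the loop, concatenate the left list, the sets $A_1,C,A_2$ if they were formed, and the right list. Discard empty sets. Keep $C$, and replace every other set by the output of a recursive call on it with the same $\rho$.

**Property (a).** A peeled padding has mass at most $(1+\eta)M/2\le3M/4$. The sets $A_1$ and $A_2$ have mass below $M/2$, since neither ball was light. So the recursion has at most $D$ levels.

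The peeled balls are disjoint from each other and from the final $A$. Each padding has at most $1+\eta$ times the mass of its ball. Moreover,
$$\mu(A_1)+\mu(C)+\mu(A_2)\le\mu(A)+\mu(\hat B^+\setminus B^+)+\mu(\hat B^-\setminus B^-)\le(1+2\eta)\mu(A).$$
So each level of the recursion multiplies the total mass by at most $1+2\eta$.

**Property (b).** Every output set is the set $C$ of some call. Its vertices reach the corresponding $z$ within distance $\lambda\rho/2$, and are reached from $z$ within the same distance.

**Property (c).** Consider a path in $G[A]$ of length at most $\rho$.

Suppose an out-ball is peeled. The part of the path before its first vertex in $B^+$ lies in $A\setminus B^+$. The rest lies in $\hat B^+$, because the path has length at most $\rho$. All sets produced later in the loop precede $\hat B^+$, so the order is correct. Peeling an in-ball is symmetric, using the last vertex in $B^-$.

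Suppose the three sets are formed. The part before the first vertex in $B^+$ lies in $A_1$, and the rest lies in $\hat B^+$. Within the rest, the part up to the last vertex in $B^-$ lies in $\hat B^-$, and hence in $C$. What remains lies in $A_2$.

Each piece has length at most $\rho$. Induction over the loop and the recursion proves (c).

**Running time.** For $\beta=1,2,4,\dots$, grow both balls by Dijkstra's algorithm. Abort a search just before its settled mass would exceed $\beta$. A search takes $O(\beta\log n)$ time, and it finishes exactly when its padding has mass at most $\beta$. Stop when a search has finished with a light ball, which we then peel, or when both searches have finished.

A peeled ball was not found with budget $\beta/2$, so its padding has mass more than $\beta/2$. The searches thus cost $O(\log n)$ per unit of mass deleted from $A$. Forming the three sets happens once and costs $O(M\log n)$. Each of the $D=O(\log n)$ recursion levels has total mass $O(\mu(U))$, which gives the bound. ∎

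### 4.2 All Distance Scales

**Proof of Theorem 6.** Let $\Delta_j=2^{L-j}$ and $\rho_j=\Delta_j/(2\lambda)$. We build an ordered tree whose nodes carry vertex sets. The root has depth $0$ and carries $V$. A node of depth $j\le L$ carrying $U$ has the sets of $\mathrm{Split}(U,\rho_j)$ as its children, in order.

By (b), two vertices in a node of depth $j\ge1$ are at distance at most $\Delta_j$ in $G$. Since $\Delta_{L+1}=1/2$, the leaves carry single vertices. The layout lists the leaves from left to right, so every node corresponds to an interval of positions. Applying (c) to one-vertex paths shows that every vertex appears.

By (a), the total mass at any depth is at most
$$(1+2\eta)^{D(L+1)}\cdot4m\le 4em\le11m .$$
Every vertex has mass at least $m/n$, so $N\le11n$. The construction takes $O(mL\log^2n)$ time.

**Placing a path.** Fix a shortest path $P$, and let $\ell(v)$ be the length of its prefix ending at $v$. A *$j$-segment* is a maximal subpath on which $\lfloor\ell(v)/\rho_j\rfloor$ is constant. It has length less than $\rho_j$. Since $\rho_j=2\rho_{j+1}$, every $(j+1)$-segment lies inside a $j$-segment.

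We assign each vertex of $P$ to a node containing it at each depth, starting with the root. We maintain the following invariant:

> For every $j$-segment and every node $X$ of depth $j$, the vertices of the segment assigned to $X$ are consecutive on $P$.

These vertices form a path of length less than $\rho_j$ inside the set of $X$. Use (c) to assign its pieces to children of $X$ in increasing order.

Each child then receives consecutive vertices of each $j$-segment, and hence of each $(j+1)$-segment. So the invariant holds at the next depth. The leaves assigned to the vertices give the placement.

**Counting crossings.** Charge each edge of $P$ to the deepest node to which both of its ends are assigned. This node is not a leaf, and the two ends are assigned to different children of it.

Fix a cut $c$. An edge charged to $X$ can cross $c$ only if the interval of $X$ contains both $c$ and $c+1$. At most one node of each depth has this property. Let $X$ be such a node, of depth $j\le L$.

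Because $P$ is a shortest path, the values $\ell(v)$ of the vertices assigned to $X$ differ by at most $\Delta_j=2\lambda\rho_j$. For the root, this holds because $P$ has length at most $nW\le\Delta_0$. These vertices therefore meet at most $2\lambda+1$ of the $j$-segments. At most $2\lambda$ edges charged to $X$ join different $j$-segments.

Within one $j$-segment, the vertices assigned to $X$ visit its children in increasing order. Let $X_c$ be the child whose interval contains $c$. A charged edge of the segment that crosses $c$ must enter $X_c$, leave $X_c$, or jump over $X_c$. There are at most two such edges.

So at most $2\lambda+2(2\lambda+1)=6\lambda+2$ edges charged to $X$ cross $c$. Summing over the depths gives
$$\kappa=(6\lambda+2)(L+1)=O(\log^2n\,\log^2(nW)). \qquad ∎$$

## 5 Lower Bounds for Deterministic Hub Sets

Both proofs use a hub set to find one successful test among many. The paths that must be hit are unique shortest paths, so the results do not depend on the tie-breaking rule.

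### 5.1 Running Tests along Shortest Paths

Fix a constant $d\ge2$ and positive integers $X,Y,K,Z$. Put $t_i=(i-1)(Z+1)$ and $R=X+K(Z+1)Y$.

A *scanner* has a finite state set $\Sigma$, a start state $\sigma_0$, a set of accepting states, and a transition function $\tau$. Its input is a triple $(x,y,i)\in[X]^d\times[Y]^d\times[K]$. It runs rounds $r=0,\dots,Z-1$, each with steps $k=1,\dots,d$. At step $k$ of round $r$, its *position* is
$$p=x+(t_i+r)y+(y_1,\dots,y_{k-1},0,\dots,0)\in[R]^d,$$
and it replaces its state $\sigma$ by $\tau(i,r,k,p,y_k,\sigma)$. It accepts if its final state is accepting.

At step $k$ the scanner can use $i$, $y_k$ and $x_k=p_k-(t_i+r)y_k$. On arguments that never arise from an input, $\tau$ takes arbitrary values.

**Lemma 13.** *Given a scanner, let $\Lambda=Z|\Sigma|+K$ and $h=\lceil K\Lambda/2\rceil$. One can build a graph with $n=\Theta(K\Lambda R^d)$ vertices, $O(nY)$ edges and positive integer weights polynomial in $n$. This takes $O(nY)$ evaluations of $\tau$ and $\widetilde O(nY)$ further time.*

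*Any $h$-hub set $H$ of this graph yields, in $\widetilde O(|H|Y^d)$ time, a list of at most $|H|Y^d$ triples. If for some $x,y$ the scanner accepts $(x,y,i)$ for at least $K/2$ values of $i$, then the list contains an accepted triple.*

*Proof.* Every vertex has an index $i\in[K]$, a position $p\in[R]^d$ and a clock $\theta\in\mathbb Z^d$. Let $B=2\Lambda K+1$. A *move* in coordinate $k$, with duration $\delta\ge1$ and speed $u\in[Y]$, is an edge that adds $\delta$ to $\theta_k$ and $\delta u$ to $p_k$. It has weight $B\delta u^2$. Moves that would leave $[R]^d$ are omitted. The graph has three parts.

- **Modules.** Module $i$ has layers $0,\dots,dZ$, each with a vertex for every pair $(p,\sigma)$. In layer $0$ all clock coordinates equal $t_i$. The edges after layer $dr+k-1$ are the moves of duration $1$ in coordinate $k$, one for each speed $u$. Such a move changes the state to $\tau(i,r,k,p,u,\sigma)$.
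- **Delays.** For each $i$ and $p$ there is a path with $\Lambda$ new vertices, whose clock coordinates all equal $t_i+Z$. It is entered from the vertices in the last layer of module $i$ that have position $p$ and an accepting state. The entering edges and the path edges have weight $1$.
- **Jumps.** For each $i<i'$, the ends of the delays of index $i$ lead to the vertices with state $\sigma_0$ in layer $0$ of module $i'$. A jump makes one move in each coordinate, in order, with duration $t_{i'}-t_i-Z\ge1$ and any speed. It passes through $d-1$ layers of positions private to the pair $(i,i')$, whose vertices have index $i$. Its first move has additional weight $2\Lambda(i'-i-1)$.

There are $O(KZ|\Sigma|R^d)$ module vertices, $K\Lambda R^d$ delay vertices and $O(K^2R^d)$ jump vertices. The end of a delay has at most $KY$ outgoing edges, and every other vertex has at most $Y$. The size bounds follow.

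Fix $x,y$. Let $I$ be the set of indices $i$ for which $(x,y,i)$ is accepted, and suppose $|I|\ge K/2$. Let $i_1=\min I$ and $i_2=\max I$. Let $Q$ be the path that starts in layer $0$ of module $i_1$, with position $x+t_{i_1}y$ and state $\sigma_0$. It always uses speed $y_k$ in coordinate $k$, visits exactly the modules in $I$, and stops at the end of a delay of index $i_2$. It has at least $|I|\Lambda$ vertices, and hence at least $h$.

We claim that $Q$ is the unique shortest path between its ends. In coordinate $k$, any path between these ends has total duration $T=t_{i_2}+Z-t_{i_1}$ and total displacement $Ty_k$. Its moves in that coordinate therefore satisfy
$$\sum\delta u^2=Ty_k^2+\sum\delta(u-y_k)^2 .$$
So using a wrong speed costs at least $B$ more in move weights. The delays and additional weights of $Q$ total at most $2\Lambda K<B$. Hence a shortest path uses only the correct speeds.

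Such a path simulates the scanner in each module it enters, so it can visit only modules in $I$. Visiting a module costs $\Lambda$ in delay, while skipping it costs $2\Lambda$. The unique best choice is to visit all of $I$, which proves the claim.

Thus $H$ meets $Q$. Every vertex of $Q$ has its index in $I$ and satisfies $p_k=x_k+\theta_ky_k$ for all $k$. For each vertex of $H$ and each $y\in[Y]^d$, solve these equations for $x$. List $(x,y,i)$ if $x\in[X]^d$, where $i$ is the index of the vertex. The hub on $Q$ contributes an accepted triple. ∎

In this graph $n/h=O(R^d)$. A hub set of size $n^{1+o(1)}/h$ therefore gives a list of $R^dY^dn^{o(1)}$ triples. When $R$ is close to $X$, this saves a factor of about $K$ over trying all triples.

### 5.2 Proof of Theorem 4

Suppose such an algorithm exists, with $\epsilon<1/8$. Let $\varphi$ be a CNF formula with $c\ge1$ distinct clauses of constant width $\omega$. After adding $O(1)$ unused variables, we may assume it has $\nu=18a+4g$ variables, where $g=\lceil\epsilon a\rceil$.

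Set $d=3$, $Y=2^a$ and $X=2^{4a+g}$. Encode an assignment as $(x,y,\xi,z)$, with
$$x\in[X]^3,\qquad y\in[Y]^3,\qquad \xi\in[2^g],\qquad z\in\{0,1\}^{3a}.$$

**Arithmetization.** Take the first $\lceil3a/g\rceil+1$ primes larger than $2c\omega2^g$. There are $O(1)$ of them, each is $2^{g+o(\nu)}$ by Bertrand's postulate, and their product exceeds $2^{3a}$. We do the following for each such prime $q$.

For each of the $g$ variables encoded by $\xi$, interpolate its value on $[2^g]$ by a polynomial over $\mathbb F_q$ of degree less than $2^g$. Represent a negated variable by one minus this polynomial. For a clause $C$, let $f_C=1-\prod(1-\ell)$, where $\ell$ ranges over the polynomials of the literals of $C$ on these $g$ variables. Define
$$Q_{x,y}(\xi)=\sum_{z}\ \prod_{C\text{ not satisfied by }x,y,z}f_C(\xi).$$

This polynomial has degree less than $q/2$. For $\xi\in[2^g]$, its value is the number of $z$ for which $(x,y,\xi,z)$ satisfies $\varphi$, modulo $q$. One value can be computed in $2^{3a+o(\nu)}$ time.

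**The verifier.** For every $x,y$, guess a polynomial $Q'_{x,y}$ of degree less than $q/2$. Tabulate all its values, and reject unless it vanishes on $[2^g]$. In total this takes $2^{15a+5g+o(\nu)}$ time.

Let $K=q$, and identify $[q]$ with $\mathbb F_q$. We build a scanner that accepts $(x,y,i)$ exactly when $Q_{x,y}(i)\ne Q'_{x,y}(i)$. Its state holds a running sum, a running product and one flag, so $|\Sigma|=2q^2$. It has two groups of rounds.

- There is one round for each pair $(z,C)$, grouped by $z$. The flag records whether $C$ is satisfied by $z$ or by a variable encoded in some $x_k$ or $y_k$. If it is not, the product is multiplied by $f_C(i)$. After the last clause for $z$, the product is added to the sum and reset to $1$.
- There is one round for each $y^*\in[Y]^3$. The flag records whether $y=y^*$. If so, the last step of the round recovers all of $x$ from the position and subtracts $Q'_{x,y}(i)$ from the sum.

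The scanner accepts if the final sum is nonzero. It has $Z=(c+1)2^{3a}$ rounds, and each transition takes $2^{o(\nu)}$ time using tables.

The verifier builds the graph of Lemma 13 and runs the hub algorithm. It then tests $Q_{x,y}(i)=Q'_{x,y}(i)$ directly for every listed triple. It accepts if all tests pass for all the primes.

**Correctness.** If $\varphi$ is unsatisfiable, the guess $Q'=Q$ passes.

If $\varphi$ is satisfiable, then for some $(x,y,\xi)$ the number of satisfying $z$ lies between $1$ and $2^{3a}$. This number is nonzero modulo one of the primes. For that prime $Q_{x,y}\ne Q'_{x,y}$, since the latter vanishes at $\xi$. The two polynomials then differ at more than $q/2$ points. By Lemma 13, a listed triple exposes the difference, and the verifier rejects.

**Running time.** Up to factors $2^{o(\nu)}$, we have
$$R=2^{4a+g},\qquad \Lambda=2^{3a+2g},\qquad n=2^{15a+6g},\qquad m\le2^{16a+6g}.$$
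The list has $2^{15a+3g+o(\nu)}$ triples, so testing it takes $2^{18a+3g+o(\nu)}=2^{\nu-g+o(\nu)}$ time. Guessing the polynomials and building the graph are faster. So is the hub algorithm, because
$$(9/8-\epsilon)(16a+6g)\le18a+7g-16\epsilon a\le18a-9g+O(1).$$

Finally, $g/\nu$ tends to $\epsilon/(18+4\epsilon)$, which does not depend on $\omega$. This contradicts NSETH. ∎

### 5.3 Proof of Theorem 5

We use the following theorem of Ben-Sasson and Viola [BV14], which builds on Williams [Wil13]. Let $\mathcal C_\nu$ be a class of functions on $\nu$ bits that is efficiently closed under projections. Consider conjunctions of $\mathrm{poly}(\nu)$ disjunctions, each of three functions from $\mathcal C_{\nu+O(\log\nu)}$. Suppose that in deterministic time $2^\nu/\nu^{\omega(1)}$ one can distinguish conjunctions that accept all inputs from those that accept at most a $\nu^{-10}$ fraction. Then some function in $\mathsf E^{\mathsf{NP}}$ lies outside $\mathcal C_\nu$ for infinitely many $\nu$.

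Take $\mathcal C_\nu$ to be the formulas of size $\nu^{\log\nu}$. After negating the conjunction, it suffices to solve the following problem in time $2^{(1-\Omega(1))\nu}$. We are given a formula of size $2^{o(\nu)}$ that is either unsatisfiable or satisfied by at least half of all assignments, and we must decide which.

Assume $\epsilon\le1$. Choose $d$ with $\epsilon(d+1)\ge3$, and a constant $0<\zeta\le\min\{1/(d+4),\gamma/2\}$. After adding $O(1)$ unused variables, write $\nu=d(2a+g)+g$ with $g=\lceil\zeta a\rceil$. Set
$$Y=2^a,\qquad X=2^{a+g},\qquad K=2^g,$$
and identify assignments with triples $(x,y,i)$.

Balance the formula and apply Barrington's theorem [Bar89]. This gives a width-$5$ branching program of length $Z=2^{o(\nu)}$. A five-state scanner executes one instruction per round, at a step where the variable read by that instruction is available.

If half of all assignments satisfy the formula, then some pair $(x,y)$ has at least $K/2$ accepted triples. It is therefore enough to evaluate the formula on the list from Lemma 13.

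Up to factors $2^{o(\nu)}$, we have
$$R=2^{a+g},\qquad h=2^{2g},\qquad n=2^{d(a+g)+2g},\qquad m\le2^{(d+1)a+(d+2)g}.$$
In particular, $h\le n^\gamma$ for large $\nu$. The list has $2^{d(2a+g)+o(\nu)}=2^{\nu-g+o(\nu)}$ triples. Building the graph and computing the hubs also take at most $2^{\nu-g+o(\nu)}$ time, since
$$(2-\epsilon)\big((d+1)a+(d+2)g\big)\le(2d-1)a+(2d+4)g\le2da+dg+O(1).$$
As $g=\Omega(\nu)$, this is the required algorithm. ∎

## 6 Open Questions

- Our bounds do not determine the best deterministic time for each $h$. Can a $\sqrt n$-hub set of size $\widetilde O(\sqrt n)$ be found in near-linear time? The instances in Theorem 4 have $h\approx n^{1/5}$, so they do not exclude this.
- The layout depends on $\log W$. Does Theorem 6 hold for arbitrary real weights, with a strongly polynomial near-linear construction?
- Theorem 2 concerns one given graph, whereas a single random sample can serve all graphs $G\setminus F$ with $|F|\le f$. Does the third part of Corollary 3 extend to directed graphs?
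- Our construction is sequential. Can it be carried out with $\widetilde O(mn/h)$ work and $\widetilde O(h)$ depth?
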